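# A third-order Gross–Witten–Wadia transition in anisotropic lattice gauge theory in three and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Wilson's $U(n)$ and $SU(n)$ lattice gauge theories on $\mathbb Z^d$, $d\ge3$, with 't Hooft coupling $\tau$ on temporal plaquettes and $\varepsilon$ on spatial plaquettes. For $\tau$ in any bounded interval and $|\varepsilon|$ below a threshold independent of $n$ and of the volume, we construct the large-$n$ limit of the free energy and of all Wilson loops. The free energy has a phase transition of exactly third order along an analytic curve $\tau=\tau_c(\varepsilon)$, where the eigenvalue distribution of a temporal plaquette opens a gap. This establishes, on sufficiently anisotropic lattices, the transition that Gross and Witten suggested for the four-dimensional theory.

## 1. Introduction

Our subject is the partition function of lattice gauge theory on the box $\Lambda=\{0,\dots,L\}^d$,

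$$
Z_{n,L}(\tau,\varepsilon)=\int\exp\Big(n\tau\sum_{p}\operatorname{Re}\operatorname{Tr}U_p+n\varepsilon\sum_{q}\operatorname{Re}\operatorname{Tr}U_q\Big)\prod_e dU_e .\tag{1.1}
$$

Each positively oriented edge $e$ carries a matrix $U_e$ in $U(n)$ or $SU(n)$, integrated with Haar measure, and $U_\ell$ is the ordered product along a loop $\ell$. The last coordinate is called time. The index $p$ runs over the plaquettes parallel to the time axis, and $q$ over the remaining, spatial, plaquettes. This is the standard Wilson action on a lattice with anisotropy $\sqrt{\tau/\varepsilon}$; see [13].

For $\varepsilon=0$, or for $d=2$, the $U(n)$ integral is a power of the Toeplitz determinant $D_n(n\tau)=\det(I_{i-j}(n\tau))_{i,j=0}^{n-1}$. Gross and Witten [10] and Wadia [20] found that

$$
\lim_{n\to\infty}\frac{\log D_n(n\tau)}{n^2}=
\begin{cases}\tau^2/4,&0\le\tau\le1,\\ \tau-\frac12\log\tau-\frac34,&\tau\ge1,\end{cases}\tag{1.2}
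$$

so that the third derivative jumps at $\tau=1$. This one-plaquette integral is now understood in great detail. In particular, Chen, Xu and Zhao [5] added a logarithmic term to the potential, obtained the expansions in both phases through the constant term, and showed that the transition survives this perturbation.

The question raised by Gross and Witten concerns a different perturbation: does the transition survive the passage to four dimensions, where the plaquettes interact? Green and Samuel [9] outlined an argument for a transition when $d>2$. For $\varepsilon=\tau$, simulations point to a third-order transition when $d=3$, possibly accompanied by a second-order one [2], and to a first-order transition when $d=4$ [15].

The rigorous large-$n$ theory on $\mathbb Z^d$, $d\ge3$, has been developed in the regime where all couplings are small, far from any transition. We refer to Chatterjee [4], Jafarov [12], Shen, Zhu and Zhu [18], Nissim [16], Cao, Nissim and Sheffield [3], and, for the heat-kernel action, Lemoine [14]. Shen [17] recently proved a mass gap with large couplings in some lattice planes. There the other couplings must be $O(n^{-2})$, so they vanish in the 't Hooft limit.

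Here we prove that the third-order transition occurs in (1.1), in infinite volume, for every $d\ge3$ and every small fixed $\varepsilon$. We know of no earlier proof of a third-order transition in an interacting lattice gauge theory with $d\ge3$.

### 1.1 Statement of results

**Theorem 1.1.** *Let $d\ge3$ and $\tau_0>1$. There is $\varepsilon_0>0$ such that, for $0\le\tau\le\tau_0$ and $|\varepsilon|<\varepsilon_0$, the limit*

$$
f(\tau,\varepsilon)=\lim_{n,L\to\infty}\frac{\log Z_{n,L}(\tau,\varepsilon)}{(d-1)\,n^2L^d}\tag{1.3}
$$

*exists, however $n$ and $L$ tend to infinity, and is the same for $U(n)$ and $SU(n)$. There is an even real-analytic function*

$$
\tau_c(\varepsilon)=1-\frac{32(d-2)}{225}\,\varepsilon^2+O(\varepsilon^4)\tag{1.4}
$$

*such that $f=f_-$ for $\tau\le\tau_c(\varepsilon)$ and $f=f_+$ for $\tau\ge\tau_c(\varepsilon)$, where $f_\pm$ are real-analytic in neighborhoods of these two sets. As $\tau\to\tau_c$,*

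$$
f_+-f_-=-\frac{\kappa(\varepsilon)}6(\tau-\tau_c)^3+O\big((\tau-\tau_c)^4\big),\qquad \kappa(\varepsilon)=1+O(\varepsilon^2)>0 .\tag{1.5}
$$

The next theorem describes the two phases. We write $\operatorname{tr}=\frac1n\operatorname{Tr}$.

**Theorem 1.2.** *Let $(\tau,\varepsilon)$ be as in Theorem 1.1. For each $n$, let $\mathbb P_n$ be any translation-invariant Gibbs measure on $\mathbb Z^d$ for the action in (1.1).*

1. *For every loop $\ell$, $\operatorname{tr}U_\ell$ converges in probability to a constant $W(\ell)$ that does not depend on the choice of $\mathbb P_n$.*
2. *The spectral measure of a temporal plaquette converges weakly in probability to an even measure $\psi(\theta)\,d\theta$. For $\tau<\tau_c$, $\psi$ is analytic and positive on the circle. For $\tau=\tau_c$, its only zero is a double zero at $\theta=\pi$. For $\tau>\tau_c$, it is supported on an arc $[-\theta_c,\theta_c]$, $\theta_c<\pi$, and vanishes like a square root at the endpoints. As $\tau\downarrow\tau_c$, $\pi-\theta_c$ is asymptotic to a positive multiple of $\sqrt{\tau-\tau_c}$.*
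3. *There are $C,c>0$ such that $|W(\ell)|\le C^ke^{-ckl}$ for every rectangle $\ell$ with spatial side $k$ and temporal side $l$.*

**Remark 1.3.** By (1.4), the ray $\varepsilon=\tau/A^2$ crosses the critical curve transversally when $A$ is large. The theory with a large fixed anisotropy $A$ therefore has a third-order transition in its single coupling constant. By part 3, both phases confine.

**Remark 1.4.** Our method does not reach the isotropic line $\varepsilon=\tau$. For $d=4$, the simulations quoted above indicate that some restriction on $\varepsilon$ is necessary. As a purely heuristic comparison for $d=3$, the first two terms of (1.4) meet the isotropic line at $\tau\approx0.89$, while the value reported in [15] is $\tau\approx0.86$.

We condition on the spectra of the temporal plaquettes and integrate out everything else. For a fixed number of weakly interacting matrices, this strategy was used by Figalli and Guionnet [8], building on the solution of loop equations in weighted norms by Collins, Guionnet and Maurel-Segala [6]. Expansions in the spatial coupling are also familiar in physics [1]. The difficulty here is uniformity in the volume, because rotating one plaquette moves a whole half-line of edge variables. We overcome it by solving at the same time for the Wilson loops and for the conditional expectation of the total force on each half-line.

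Section 2 derives the loop equations, and Section 3 solves them. Section 4 treats the resulting equilibrium problem. The two theorems are proved in Sections 5 and 6, and the coefficient in (1.4) is computed in the Appendix. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$ and $\tau_0$.

## 2. Loop equations for fixed plaquette spectra

### 2.1 Temporal gauge

Let $X$ be the set of positively oriented spatial edges of $\mathbb Z^d$. For $x\in X$, let $t(x)$ be its time and $x+k$ its translate by $k$ time units. Distances between edges and plaquettes are $\ell^\infty$ distances between their minimal vertices.

The temporal edges of $\Lambda$ form a forest, so their variables may be set to the identity when a gauge-invariant function is integrated. The temporal plaquette variables then become

$$
P_x=U_xU_{x-1}^{-1},\qquad x\in X_\Lambda:=\{x\subset\Lambda:\ t(x)\ge1\}.
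$$

Let $\mathbb F$ be the free group on the symbols $U_x,P_x$, $x\in X$. Both symbols are assigned the time $t(x)$, and $\mathbb F_y$ is the subgroup generated by the letters of time at most $y$. An *interaction* is a finite linear combination $S$ of words in the letters $U_x^{\pm1}$ with $S=S^*$, where $w^*=w^{-1}$. For $S$ supported in $\Lambda$, put

$$
Z_n(S)=\int\exp\Big(n^2\tau\sum_{x\in X_\Lambda}\operatorname{Re}\operatorname{tr}P_x+n^2\operatorname{tr}S\Big)\prod_{x\subset\Lambda}dU_x .\tag{2.1}
$$

Then $Z_{n,L}=Z_n(S_\Lambda)$, where $S_\Lambda=\varepsilon\sum_{q\subset\Lambda}S_q$ and $S_q=\frac12(U_q+U_q^{-1})$.

For a real measure $\mu$ on the circle, write

$$
\hat\mu(k)=\int e^{ik\theta}d\mu,\qquad \|\mu\|^2=\sum_{k\ge1}\frac{|\hat\mu(k)|^2}{k}.
$$

Thus $\|\mu\|^2$ is the logarithmic energy. By Hiai and Petz [11], the spectral measure of a Haar matrix in $U(n)$ satisfies a large deviation principle in the weak topology, with speed $n^2$ and rate function $\|\mu\|^2$. The same holds for $SU(n)$. Indeed, multiplying a Haar matrix in $SU(n)$ by $e^{i\alpha/n}$, with $\alpha$ uniform on $[0,2\pi)$, gives a Haar matrix in $U(n)$.

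**Lemma 2.1.** *There is $r_0\in(1-\frac1{2\tau_0},1)$, depending only on $d$ and $\tau_0$, with the following property. Suppose that, for each $x$, the moduli of the coefficients of the words of $S$ containing $U_x^{\pm1}$ sum to at most $2d$. Then, under the normalized measure in (2.1), $\max_{x\in X_\Lambda}|\operatorname{tr}P_x|\le r_0$ with probability tending to one as $n\to\infty$.*

*Proof.* Given the other variables, $U_x$ has density at most $e^{4(\tau_0+d)n^2}$ with respect to Haar measure, and hence so does $P_x$. The rate function is lower semicontinuous on a compact space and infinite at point masses. It therefore exceeds $4(\tau_0+d)+1$ on $\{|\hat\mu(1)|\ge r_0\}$ when $r_0$ is close to $1$. ∎

We denote by $\mathcal M$ the compact convex set of probability measures with $|\hat\mu(1)|\le r_0$.

### 2.2 Integration by parts

Let $\mathbf C=(C_x)_{x\in X}$ be a family of conjugacy classes. Under $\mathbb E_{\mathbf C}$, take $P_x$ uniform on $C_x$ and take the $U_x$ of time $0$ Haar distributed, all independent. The other $U_x$ are determined by $U_x=P_xU_{x-1}$. By invariance of Haar measure, time $0$ can be replaced by any other time in this description. Conditioning on the classes of the $P_x$ in (2.1) replaces $e^{n^2\operatorname{tr}S}$ by $\mathbb E_{\mathbf C}e^{n^2\operatorname{tr}S}$.

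Define $J_x=J_x(S)$ by linearity from

$$
J_x(w)=\sum_{w=w'U_xw''}w''w'U_x-\sum_{w=w'U_x^{-1}w''}U_x^{-1}w''w',
$$

and set

$$
\mathcal J_x=\sum_{k\ge0}J_{x+k},\qquad G_x[K]=U_xKU_x^{-1}-U_{x-1}KU_{x-1}^{-1}.
$$

To *expand* a word at $x$ means to replace each $U_x$ by $P_xU_{x-1}$ and each $U_x^{-1}$ by $U_{x-1}^{-1}P_x^{-1}$, without cancelling. Summing over the occurrences of $P_x^{\pm1}$ in the expanded word, put

$$
\partial_xw=\sum_{w=w'P_x^{\sigma}w'',\ \sigma=\pm1}\big(w'\otimes P_x^\sigma w''-w'P_x^\sigma\otimes w''\big).
$$

Up to sign, this is Voiculescu's liberation derivation [19].

We call $\omega:\mathbb F\to\mathbb C$ a *trace* if $\omega(1)=1$, $|\omega|\le1$, $\omega(ww')=\omega(w'w)$, and $\omega$ respects the relations $U_x=P_xU_{x-1}$. Functions on $\mathbb F$ are extended linearly. The *loop equations* with data $m=(m_{x,k})$ and $S$ are

$$
\omega(P_x^k)=m_{x,k},\qquad(\omega\otimes\omega)(\partial_xw)+\omega\big(G_x[\mathcal J_x]\,w\big)=0,\tag{2.2}
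$$

for all $x\in X$, $k\ne0$ and $w\in\mathbb F_{t(x)}$.

**Proposition 2.2.** *Suppose that the spectral measure of each $C_x$ converges to $\mu_x$ as $n\to\infty$. Tilt $\mathbb E_{\mathbf C}$ by $e^{n^2\operatorname{tr}S}$. Then every limit in law of the random trace $w\mapsto\operatorname{tr}w$ almost surely solves (2.2) with $m_{x,k}=\hat\mu_x(k)$.*

*Proof.* Let $\nabla_Y$ be the derivative along $P_x\mapsto e^{sY}P_xe^{-sY}$, with the other $P$'s and the $U$'s of time $t(x)-1$ held fixed. For skew-Hermitian $Y$ this flow preserves $\mathbb E_{\mathbf C}$. We extend $\nabla_Y$ complex-linearly in $Y$. For $k\ge0$,

$$
\nabla_YU_{x+k}=U_{x+k}\big(U_x^{-1}YU_x-U_{x-1}^{-1}YU_{x-1}\big),
$$

and so $\nabla_Y\operatorname{tr}S=\operatorname{tr}(G_x[\mathcal J_x]Y)$.

Let $D$ be the left side of the second equation in (2.2), evaluated at $\omega=\operatorname{tr}$. Integrate $\nabla_Y(w_{ij}\overline De^{n^2\operatorname{tr}S})$ with $Y$ the matrix unit $E_{ij}$, and sum over $i,j$. Under the tilted measure this gives

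$$
\mathbb E|D|^2=-n^{-2}\,\mathbb E\big[\nabla_Y\overline D\,\big|_{Y=w}\big]=O(n^{-2}),
$$

since $\overline D$ is a polynomial in normalized traces of unitary words. There are countably many equations, and each is continuous in $\omega$. ∎

## 3. Solution of the loop equations

### 3.1 A rewriting rule

Give each letter $P_x^{\pm1}$ length $1$ and each letter $U_x^{\pm1}$ length $2$. Let $|w|$ be the length of the reduced word $w$.

Let $w\ne1$ have latest time $y$, and let $x$ be the edge of its leftmost letter of time $y$. Expand $w$ at $x$ and cut it just before the first occurrence of $P_x^{\pm1}$. This gives $w=w_1w_*$ with $w_1\in\mathbb F_{y-1}$. Now make a second cut, either

- just after an occurrence of $P_x^{\pm1}$, with sign $+$, or
- just before an occurrence other than the first, with sign $-$.

This gives $w=w_1w_2w_3$. In all these factors, expanded pairs that are not separated by a cut are merged back into $U_x^{\pm1}$.

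Given a function $\omega$ with $\omega(1)=1$ and a family $K=(K_x)$ of linear combinations of words, define

$$
\mathcal Rw=\sum\pm\,\omega(w_2)\,w_1w_3-w_1G_x[K_x]w_* ,\tag{3.1}
$$

where the sum is over the second cuts. The cut just after the first occurrence has $w_2=P_x^\sigma$. We call this the *leading* term, and in it we replace $\omega(w_2)$ by $m_{x,\sigma}$. If the second occurrence immediately follows the first, this cut appears with both signs, and we omit both terms. The other terms of the sum are called *minor*.

**Lemma 3.1.**

1. *In the leading term, $|w_1w_3|\le|w|$. Also $|w_1|+|w_*|\le|w|+1$.*
2. *Each minor term can be assigned an integer $s\ge2$ such that $|w_2|\le s$ and $|w_1w_3|\le|w|-\max(1,s-2)$. Each value of $s$ is used at most four times.*
3. *Every $w\neq1$ has a conjugate $\hat w$, made of letters of $w$ and with $|\hat w|\le|w|$, which either is a power of some $P_x$ or has $s\le|\hat w|-1$ in all its minor terms.*

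*Proof.* Measure the factors before any cancellation, and let $s$ be the length of $w_2$. Separating a pair adds $1$ to the total length. Hence $w_1$ and $w_3$ have total length $|w|+e-s$, where $e\le2$ is the number of separated pairs. The leading term has $s=1$ and $e\le1$, and a single cut separates at most one pair. This proves part 1.

In a minor term $s\ge2$, which suffices when $e\le1$. If $e=2$, then $w_2$ is $P_x^{-1}uP_x$ or $P_x^{-1}uU_{x-1}^{-1}$, where $u$ consists of whole letters of $w$. In the first case $u$ is nonempty, because $w$ does not contain $U_x^{-1}U_x$. So $s\ge3$ in both cases. As the second cut moves to the right, $s$ is nondecreasing and takes each value at no more than two positions. Each position carries at most two terms. This proves part 2.

For part 3, reduce $w$ cyclically, pick an edge $x$ of latest time, and suppose that the word is not a power of $P_x$. If $U_x^{-1}$ occurs, rotate it to the front. It then contributes $1$ instead of $2$ to $s$, and no letter contributes more than its length. Otherwise, rotate so that the first letter is $U_x$ or $P_x^{\pm1}$ and the last is not $P_x^{\pm1}$. The last letter then lies entirely in $w_3$, or equals $U_x$ and contributes at most $1$ to $s$. ∎

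### 3.2 Weighted norms

Fix $r\in(r_0,1)$ and $\gamma>1$ with $\alpha:=\gamma^{-4}-r>0$. We let $m$ range over the complex polydisc

$$
\mathcal D=\Big\{m:\ \sup_x|m_{x,\pm1}|<r,\quad\sup_{x,\,|k|\ge2}20^{-|k|}|m_{x,k}|<1\Big\}.
$$

A family of measures $\mu_x\in\mathcal M$ is identified with the point $m_{x,k}=\hat\mu_x(k)$ of $\mathcal D$.

For $R\ge2$, put

$$
\phi(0)=\phi(1)=\phi(2)=R,\qquad\phi(s)=\frac{R^{4s-9}}{(s-2)^2}\quad(s\ge3).
$$

Then $\phi(s)\le\phi(s+1)\le R^4\phi(s)$, and

$$
\sum_{s=2}^{N-1}\phi(s)\,\phi\big(N-\max(1,s-2)\big)\le\frac8R\,\phi(N).\tag{3.2}
$$

Indeed, the term $s=2$ is at most $\phi(N)/R$. The other terms sum to $R^{4N-10}\sum_{i+j=N-2}(ij)^{-2}\le7\phi(N)/R$, where $i,j\ge1$.

Choose in turn $R$ large, $\xi\ge R^4$ large and $\delta>0$ small, so that

$$
20^k\le r\phi(k)\ \ (k\ge2),\qquad\frac{32}R\le\frac\alpha2,\qquad4\sum_{s\ge2}\frac{\phi(s)}{\xi^{\max(1,s-2)}}\le\frac\alpha2,\qquad2\xi^5\delta\le\frac\alpha2 .\tag{3.3}
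$$

Let $b(w)$ be the earliest time in $w$. For $y\in\mathbb Z$, define

$$
\Big\|\sum c_ww\Big\|_y=\sum_{w\ne1}|c_w|\,\xi^{|w|}\gamma^{2(y-b(w))}.
$$

This is a norm modulo constants. Constants can be discarded because $G_x[1]=0$.

Let $\mathcal B$ be the open unit ball in the Banach space of pairs $(\omega,K)$ with norm

$$
\max\Big(\sup_{w\ne1}\frac{|\omega(w)|}{\phi(|w|)},\ \sup_x\frac{\|K_x\|_{t(x)}}{\delta}\Big).
$$

Here $\omega$ is an arbitrary function on $\mathbb F\setminus\{1\}$, extended by $\omega(1)=1$, and $K_x$ is a series in the words of $\mathbb F_{t(x)}\setminus\{1\}$.

**Lemma 3.2.** *Let $m\in\mathcal D$ and $(\omega,K)\in\mathcal B$. Then $\|\mathcal Rw\|_y\le\gamma^{-2}\|w\|_y$ for all $w\ne1$ and all $y$. If $\hat w$ is not a power of some $P_x$, then also $|\omega(\mathcal R\hat w)|\le\gamma^{-4}\phi(|w|)$.*

*Proof.* The words in the sum in (3.1) have earliest time at least $b(w)-1$. A word $u$ of $K_x$ produces two words in the last term. Each has length at most $|w|+|u|+5$ and earliest time at least $b(w)-1-(t(x)-b(u))$. By Lemma 3.1 and (3.3),

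$$
\frac{\|\mathcal Rw\|_y}{\|w\|_y}\le\gamma^2\Big(r+4\sum_{s\ge2}\frac{\phi(s)}{\xi^{\max(1,s-2)}}+2\xi^5\delta\Big)\le\gamma^{-2}.
$$

With $N=|\hat w|$, part 3 of Lemma 3.1, (3.2) and the bound $\phi(N+j)\le\xi^j\phi(N)$ give

$$
|\omega(\mathcal R\hat w)|\le\big(r+32/R+2\xi^5\delta\big)\phi(N)\le\gamma^{-4}\phi(|w|).\qquad∎
$$

### 3.3 The fixed point

We use the Earle–Hamilton theorem [7] in the following form. A holomorphic map of the open unit ball of a complex Banach space into the concentric ball of radius $\rho<1$ has a unique fixed point. The iterates of $0$ converge to it geometrically, with constants depending only on $\rho$.

Let $\Pi_y$ be the projection onto the words of $\mathbb F_y\setminus\{1\}$, and $\Pi_y^\perp$ the projection onto the words outside $\mathbb F_y$. For an auxiliary parameter $|\zeta|<\gamma$, define a map $(\omega,K)\mapsto(\omega',K')$ by

$$
\begin{aligned}
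\omega'(w)&=\begin{cases}\zeta\,m_{x,k},&\hat w=P_x^k,\\ \zeta\,\omega(\mathcal R\hat w),&\text{otherwise},\end{cases}\\
K'_x&=\sum_{j\ge0}\Pi_y\big(\zeta\mathcal R\Pi_y^\perp\big)^j\sum_{k\ge0}\zeta^{k+1}J_{x+k},\qquad y=t(x).
\end{aligned}\tag{3.4}
$$

Regard $J=(J_x)$ as a complex parameter with norm $\|J\|=\sup_x\|J_x\|_{t(x)}$. Since $\|J_{x+k}\|_y\le\gamma^{-2k}\|J\|$, Lemma 3.2 gives

$$
\|K_x'\|_y\le\gamma(1-\gamma^{-1})^{-2}\|J\|.
$$

Hence there is $\eta>0$ such that, for $\|J\|<\eta$, the map (3.4) sends $\mathcal B$ into the ball of radius $\gamma^{-3}$. The map is holomorphic, being a uniformly convergent series of bounded polynomial maps. It therefore has a unique fixed point in $\mathcal B$, which depends holomorphically on $(m,J,\zeta)$. We write $\omega(w;m,S)$ for its first component at $\zeta=1$ and $J=J(S)$.

**Proposition 3.3.** *Let $m\in\mathcal D$, and let $S$ be an interaction with $\|J(S)\|<\eta$. Any trace $\omega$ solving (2.2) equals $\omega(\cdot\,;m,S)$. Moreover, with $\mathcal R$ taken at the fixed point,*

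$$
\omega(wu)=\omega\big((\mathcal Rw)u\big)\quad\text{if }w\text{ has latest time }y\text{ and }u\in\mathbb F_{y-1}.\tag{3.5}
$$

*Proof.* Define $K_x$ by the second line of (3.4) with $\zeta=1$, by downward induction on $t(x)$. This is possible because $\mathcal J_x=0$ for large $t(x)$, and because the formula for $K_x$ involves only those $K_{x'}$ with $t(x')>t(x)$. The estimate above gives $\|K_x\|_{t(x)}\le\gamma^{-3}\delta$ at each step. Thus $(\omega,K)\in\mathcal B$.

Put $\langle v,u\rangle=\omega(vu)-\omega(v)\omega(u)$. We prove, by downward induction on $y$, both (3.5) and

$$
\langle\mathcal J_x,u\rangle=\langle K_x,u\rangle,\qquad t(x)=y,\ u\in\mathbb F_y .\tag{3.6}
$$

For large $y$, both sides of (3.6) vanish.

Suppose that (3.6) holds at time $y$, and let $v\in\mathbb F_y$. The words $U_x^{-1}vU_x$ and $U_{x-1}^{-1}vU_{x-1}$ have equal traces, so

$$
\omega(G_x[\mathcal J_x]v)=\langle\mathcal J_x,U_x^{-1}vU_x\rangle-\langle\mathcal J_x,U_{x-1}^{-1}vU_{x-1}\rangle=\omega(G_x[K_x]v).
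$$

Now apply (2.2) to the word $w_*uw_1$. The factor $uw_1$ contains no letter of time $y$. In $\partial_x(w_*uw_1)$, the cut before the first letter contributes $\omega(wu)$. The other cuts, together with the term containing $G_x$, contribute $-\omega((\mathcal Rw)u)$. This is (3.5) at time $y$.

Next suppose that (3.5) holds at all times later than $y$. For $u\in\mathbb F_y$ we then have

$$
\langle v,u\rangle=\langle\Pi_yv,u\rangle+\langle\mathcal R\Pi_y^\perp v,u\rangle .
$$

Iterate this identity from $v=\mathcal J_x$. The remainders tend to zero in $\|\cdot\|_y$. The times occurring in them are bounded above, so their nonconstant parts also tend to zero in $\ell^1$. This gives (3.6) at time $y$.

Finally, $\omega(w)=\omega(\hat w)$. By (3.5) with $u=1$, the pair $(\omega,K)$ is the fixed point of (3.4). ∎

The traces form a compact metrizable space. Propositions 2.2 and 3.3 therefore show that $\operatorname{tr}w\to\omega(w;\boldsymbol\mu,S)$ in probability under the tilted measure, whenever the spectral measures of the classes converge to $\boldsymbol\mu=(\mu_x)\in\mathcal M^X$. Differentiating in the coupling and integrating back, we get

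$$
\frac1{n^2}\log\mathbb E_{\mathbf C}\,e^{n^2\operatorname{tr}S}\longrightarrow\Phi(\boldsymbol\mu,S):=\int_0^1\omega(S;\boldsymbol\mu,sS)\,ds .\tag{3.7}
$$

In the same way, if also $\|J(S+S')\|<\eta$, then

$$
\Phi(\boldsymbol\mu,S+S')-\Phi(\boldsymbol\mu,S)=\int_0^1\omega(S';\boldsymbol\mu,S+sS')\,ds .\tag{3.8}
$$

If $S$ is supported in $\Lambda$, only the $\mu_x$ with $x\in X_\Lambda$ matter. Every $\boldsymbol\mu$ is a limit of spectral measures, and (3.7) holds along every convergent sequence. Hence $\Phi(\cdot,S)$ is continuous on $\mathcal M^{X_\Lambda}$, and the convergence is uniform there.

### 3.4 Locality

Take $S=\sum_q\varepsilon_qS_q$, where the $\varepsilon_q$ may now be complex and need not be finitely supported. Choose $\varepsilon_1\in(0,1)$ so that $\sup_q|\varepsilon_q|\le\varepsilon_1$ implies $\|J\|\le\eta/4$. When all $\varepsilon_q$ equal $\varepsilon$, we write $\omega(w;m,\varepsilon)$.

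**Lemma 3.4.** *For $w\ne1$ we have $\omega(w;m,S)=\sum_{j\ge1}\omega_j(w)$, where $|\omega_j(w)|\le\gamma^{-j}\phi(|w|)$. Each $\omega_j(w)$ is a polynomial in those $m_{x,k}$ and $\varepsilon_q$ that lie within distance $j$ of a letter of $w$.*

*Proof.* The fixed point vanishes at $\zeta=0$. Expand it as $\sum_{j\ge1}\zeta^j(\omega_j,K_j)$. The bound is Cauchy's estimate in $\zeta$.

We prove the last assertion by induction on $j$, together with the following one: $K_{j,x}$ is a finite sum of words with polynomial coefficients, and involves only letters and parameters within distance $j$ of $x$. The coefficient of $\zeta^j$ on the right of (3.4) is a finite sum of products of coefficients of lower order. Each explicit factor $\zeta$ accompanies one parameter $m_{x,k}$, one application of $\mathcal R$, one time shift, or one element $J_{x'}$. Each of these reaches at most distance $1$ from the letters already present. By induction, an inserted coefficient $\omega_i$ or $K_i$ reaches at most a further distance $i$. The distances therefore add up to at most $j$. ∎

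In particular, $\omega(w;m,S)$ and $K_x$ are continuous under coordinatewise convergence of the parameters. So for $\boldsymbol\mu\in\mathcal M^X$ and real $\varepsilon$, the function $\omega(\cdot\,;\boldsymbol\mu,\varepsilon)$ is a trace and satisfies (3.5).

The functions $\omega(w)$ are covariant under translations and under permutations of the spatial axes. Also, $\omega(S_q)$ is invariant under $m_{x,k}\mapsto m_{x,-k}$. For $\boldsymbol\mu\in\mathcal M^X$ and real, finitely supported couplings, these symmetries are inherited from the matrix integrals. They extend to all parameters by the identity theorem and continuity, because every sufficiently small, finitely supported $m$ with $m_{x,-k}=\overline{m_{x,k}}$ comes from probability measures.

Identify a sequence $m=(m_k)_{k\ge1}$ with the family $m_{x,\pm k}=m_k$, and define

$$
F(m,\varepsilon)=\frac{d-2}2\int_0^\varepsilon\omega(S_q;m,s)\,ds,\qquad v_k(m,\varepsilon)=\frac{\partial F}{\partial m_k}.\tag{3.9}
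$$

The factor $(d-2)/2$ is the number of spatial plaquettes per temporal plaquette. These functions are holomorphic, and real for real arguments. Cauchy's estimate gives

$$
|v_k|\le C|\varepsilon|\,20^{-k}\quad\text{on}\quad\mathcal D_0=\Big\{|m_1|<r_0,\ \sup_{k\ge2}20^{-k}|m_k|<\tfrac12\Big\}.\tag{3.10}
$$

**Proposition 3.5.** *Let $\mu^*\in\mathcal M$ be even, with moments $m^*$. For $\boldsymbol\mu\in\mathcal M^{X_\Lambda}$, put $\Delta=\sum_x\|\mu_x-\mu^*\|^2$, and let $v=\sum_kv_k(m^*,\varepsilon)\cos k\theta$. Then*

$$
\Big|\Phi(\boldsymbol\mu,S_\Lambda)-|X_\Lambda|F(m^*,\varepsilon)-\sum_x\int v\,d(\mu_x-\mu^*)\Big|\le C|\varepsilon|\Delta+CL^{d-1}.\tag{3.11}
$$

*If $w$ is a word in the $U$'s and $w_z$ runs over its translates contained in $\Lambda$, then*

$$
\sum_z\big|\omega(w_z;\boldsymbol\mu,S_\Lambda)-\omega(w;m^*,\varepsilon)\big|\le C_w\Big(\sum_x\|\mu_x-\mu^*\|+L^{d-1}\Big).\tag{3.12}
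$$

*Proof.* Set $\mu_x=\mu^*$ outside $X_\Lambda$, and write $\partial_{x,k}=\partial/\partial m_{x,k}$. On the segment from $m^*$ to $\boldsymbol\mu$, the coordinate $m_{x,k}$ can be moved by $c\,20^{|k|}$ without leaving $\mathcal D$. Apply Cauchy's estimate to each $\omega_j$ and sum over $j$. With $\rho_x$ the distance from $x$ to $w$, this gives

$$
|\partial_{x,k}\omega(w)|\le\frac{C_we^{-c\rho_x}}{20^{|k|}},\qquad|\partial_{x,k}\partial_{x',k'}\omega(w)|\le\frac{C_we^{-c(\rho_x+\rho_{x'})}}{20^{|k|+|k'|}},\tag{3.13}
$$

where $C_w$ depends only on $|w|$.

Switching on the couplings outside $\Lambda$ affects only the terms with $j\ge\operatorname{dist}(w,\Lambda^c)-1$. The resulting change in $\omega(w)$ is at most $C_we^{-c\operatorname{dist}(w,\Lambda^c)}$. The change in $\partial_{x,k}\omega(w)$ obeys the first bound in (3.13) with the extra factor $e^{-c\operatorname{dist}(w,\Lambda^c)}$. Summed over the translates of $w$ in $\Lambda$, these factors give $O(L^{d-1})$. Since

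$$
|\hat\mu_x(k)-\hat\mu^*(k)|\le\min\big(2,\ \sqrt{|k|}\,\|\mu_x-\mu^*\|\big),
$$

(3.12) follows.

For (3.11), apply Taylor's formula in $m$ to each $\omega(S_q)$ in (3.7). By the second bound in (3.13), the remainders sum to at most $C|\varepsilon|\Delta$. In the terms of order zero and one, we may pass to infinite volume at a total cost $O(L^{d-1})$. The term of order zero becomes $|X_\Lambda|F$. The coefficient of $\hat\mu_x(k)-\hat\mu^*(k)$ becomes

$$
g_k=\sum_q\int_0^\varepsilon\partial_{x,k}\,\omega(S_q;m^*,s)\,ds .
$$

By symmetry, $g_k$ depends neither on $x$ nor on the sign of $k$. Counting the pairs $(x,q)$ modulo translations in two ways gives $2g_k=v_{|k|}$. ∎

## 4. The equilibrium measure

We seek an even measure $\mu^*$ that is the equilibrium measure in the field $\tau\cos\theta+\sum_kv_k(m,\varepsilon)\cos k\theta$, where $m$ is its own moment sequence. In the variable $s=\sin^2(\theta/2)$, this field is

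$$
V(s)=\tau(1-2s)+\sum_{k\ge1}v_k(m,\varepsilon)\,T_k(1-2s),
$$

where $T_k$ is the Chebyshev polynomial. For $|s|\le3$ we have $|T_k(1-2s)|\le15^k$. By (3.10), the series is holomorphic there and is $O(\varepsilon)$.

### 4.1 A prescribed endpoint

For $|a|<2$, take the branch $\sqrt{z(z-a)}\sim z$ cut along $[0,a]$, and define

$$
\begin{aligned}
H(z)&=1+\frac1{2\pi i}\oint_{|s|=5/2}\frac{V'(s)\sqrt{s(s-a)}}{s-z}\,ds,\\
M_k&=\frac1{2\pi i}\oint_{|z|=2}\frac{T_k(1-2z)H(z)}{\sqrt{z(z-a)}}\,dz .
\end{aligned}\tag{4.1}
$$

Uniformly for $|z|\le2$,

$$
H(z)=1+\tau a-2\tau z+O(\varepsilon).\tag{4.2}
$$

Suppose that the parameters are real and $0<a\le1$. Shrinking the first contour shows that $H(z)/\sqrt{z(z-a)}-V'(z)$ continues analytically to $\mathbb C\setminus[0,a]$ and behaves like $1/z$ at infinity. It is therefore the Cauchy transform of

$$
d\sigma(s)=\frac{H(s)\,ds}{\pi\sqrt{s(a-s)}},\qquad0<s<a .
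$$

So $\sigma$ has mass one and $M_k=\int T_k(1-2s)\,d\sigma$. Moreover, the function

$$
\int\log|s-s'|\,d\sigma(s')+V(s)\tag{4.3}
$$

is constant on $[0,a]$ and has derivative $H(s)/\sqrt{s(s-a)}$ on $(a,1]$.

With $V$ held fixed, differentiating (4.1) gives $\partial_aH(z)=-\frac{H(z)-H(a)}{2(z-a)}$. Consequently

$$
\frac{\partial}{\partial a}\frac{H(z)}{\sqrt{z(z-a)}}=\frac{H(a)}{2(z-a)\sqrt{z(z-a)}} .\tag{4.4}
$$

### 4.2 Self-consistency and the two phases

The map $M=(M_k)$ is holomorphic in $(m,a,\tau,\varepsilon)$, with values in the sequence space normed by $\sup_k20^{-k}|m_k|$. At $\varepsilon=0$ it does not depend on $m$.

Consider the compact curve $\varepsilon=0$, $a=\min(1,1/\tau)$, $0\le\tau\le\tau_0$. Along it, $\sigma$ is a probability measure and

$$
0\le M_1=1-a+\frac{\tau a^2}2\le1-\frac1{2\tau_0}<r_0 .\tag{4.5}
$$

Thus $M\in\mathcal D_0$. By the implicit function theorem, the equation $m=M$ has a holomorphic solution $m(a,\tau,\varepsilon)\in\mathcal D_0$ in a complex neighborhood of the curve. It is real for real arguments.

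Insert this solution into $H$, and put $h(a,\tau,\varepsilon)=H(a)=1-\tau a+O(\varepsilon)$. We have $(I-D_mM)\,\partial_am=\partial_aM$ with $D_mM=O(\varepsilon)$. Hence (4.4) implies

$$
h(a,\tau,\varepsilon)=0\quad\Longrightarrow\quad\partial_am(a,\tau,\varepsilon)=0 .\tag{4.6}
$$

For $\tau$ near $[1,\tau_0]$, the equation $h=0$ has an analytic solution $a_+(\tau,\varepsilon)=1/\tau+O(\varepsilon)$, with $\partial_\tau a_+<0$. Define the analytic function $\tau_c(\varepsilon)$ by $a_+(\tau_c,\varepsilon)=1$. We take

$$
a=1\quad\text{for }\tau\le\tau_c,\qquad a=a_+(\tau,\varepsilon)\quad\text{for }\tau\ge\tau_c .
$$

Then $H(a)>0$ for $\tau<\tau_c$, and $H(a)=0$ for $\tau\ge\tau_c$. For small $\varepsilon$, (4.2) shows that $H>0$ on $[0,1]$ if $\tau\le\frac12$, and that $H'<0$ on $[0,1]$ if $\tau\ge\frac12$. In all cases $H>0$ on $[0,a)$ and $H<0$ on $(a,1]$.

Let $\mu^*$ be the even lift of $\sigma$ to the circle. It is a probability measure with moments $m^*=m(a,\tau,\varepsilon)$, satisfying $|m_1^*|<r_0$, and it has the bounded density

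$$
\psi(\theta)=\frac{H(\sin^2\frac\theta2)\,\cos\frac\theta2}{2\pi\sqrt{a-\sin^2\frac\theta2}},\qquad|\theta|<\theta_c,\quad\sin^2\frac{\theta_c}2=a .\tag{4.7}
$$

Up to a constant, (4.3) equals $2\int\log|e^{i\theta}-e^{i\theta'}|\,d\mu^*(\theta')+V$. By the sign of $H$, this function attains its maximum at every point of the support of $\mu^*$. Expanding the square, we obtain for every probability measure $\mu$

$$
-\|\mu\|^2+\int V\,d\mu\le-\|\mu^*\|^2+\int V\,d\mu^*-\|\mu-\mu^*\|^2 .\tag{4.8}
$$

## 5. Proof of Theorem 1.1

Let $S$ be an interaction in $\Lambda$ that satisfies the hypotheses of Lemma 2.1 and Proposition 3.3. Put

$$
\Psi(\boldsymbol\mu,S)=\sum_{x\in X_\Lambda}\big(\tau\operatorname{Re}\hat\mu_x(1)-\|\mu_x\|^2\big)+\Phi(\boldsymbol\mu,S).
$$

By Lemma 2.1, restricting the spectral measures in (2.1) to $\mathcal M$ changes $Z_n(S)$ by a factor $1+o(1)$. Under the product Haar measure, the $P_x$ are independent Haar matrices. The large deviation principle, the uniform convergence in (3.7) and Varadhan's lemma give

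$$
\Psi(\boldsymbol\mu',S)\le\liminf_{n\to\infty}\frac{\log Z_n(S)}{n^2}\le\limsup_{n\to\infty}\frac{\log Z_n(S)}{n^2}\le\sup_{\mathcal M^{X_\Lambda}}\Psi(\cdot,S)\tag{5.1}
$$

for every $\boldsymbol\mu'$ with $|\hat\mu'_x(1)|<r_0$ for all $x$.

Define

$$
f(\tau,\varepsilon)=\tau m_1^*-\|\mu^*\|^2+F(m^*,\varepsilon).\tag{5.2}
$$

Take $\varepsilon_0$ so small that $C\varepsilon_0\le\frac12$ in (3.11). Combining (3.11) with (4.8), we find

$$
\Psi(\boldsymbol\mu,S_\Lambda)\le|X_\Lambda|f-\tfrac12\Delta+CL^{d-1}.\tag{5.3}
$$

For the constant family $\mu_x=\mu^*$, (3.11) gives $\Psi\ge|X_\Lambda|f-CL^{d-1}$. Therefore

$$
\limsup_{n\to\infty}\big|n^{-2}\log Z_{n,L}-(d-1)L^df\big|\le CL^{d-1}.\tag{5.4}
$$

Tile a larger box of side $L'$ by translates of $\Lambda$, and delete the plaquettes that lie in no tile. This shows that the ratios in (1.3) for $L$ and $L'$ differ by at most $C(1/L+L/L')$, uniformly in $n$. Together with (5.4), this proves (1.3).

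Next, use $\mu^*(\tau)$ as the trial measure in (5.1) at another coupling $\tau'$. We get

$$
f(\tau',\varepsilon)\ge f(\tau,\varepsilon)+(\tau'-\tau)\,m_1^*(\tau,\varepsilon).
$$

Since this holds for all $\tau,\tau'$ and $m_1^*$ is continuous, $\partial_\tau f=m_1^*$.

At $\tau=0$, the function (4.3) is constant on the whole circle, so $m_k^*=kv_k/2$. Then $\|\mu^*\|^2=\frac14\sum_kkv_k^2$, and $f(0,\varepsilon)$ is analytic by (3.10).

Put $m^-=m(1,\tau,\varepsilon)$ and $m^+=m(a_+(\tau,\varepsilon),\tau,\varepsilon)$. The functions

$$
f_-=f(0,\varepsilon)+\int_0^\tau m_1^-\,d\tau',\qquad f_+=f_-(\tau_c,\varepsilon)+\int_{\tau_c}^\tau m_1^+\,d\tau'
$$

are analytic as required, and they agree with $f$ on the two sides of the critical curve.

At $\tau=\tau_c$ we have $m^+=m^-$, and (4.6) gives $\partial_\tau m^+=\partial_\tau m^-$. So the expansion (1.5) holds with the analytic function

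$$
\kappa(\varepsilon)=\partial_\tau^2(m_1^--m_1^+)\big|_{\tau=\tau_c}.
$$

For $\varepsilon=0$, (4.5) gives $m_1^-=\tau/2$ and $m_1^+=1-1/(2\tau)$. Hence $\kappa(0)=1$, and $\kappa>0$ for small $\varepsilon$.

Finally, for $U(n)$, multiply the variable of the spatial edge from $z$ in direction $i$ by $(-1)^{z_1+\dots+z_{i-1}}$. This changes the sign of every $U_q$ and fixes every $U_p$. Thus $f$ is even in $\varepsilon$, and so are $\tau_c$ and $\kappa$. The coefficient in (1.4) is computed in the Appendix. ∎

## 6. Proof of Theorem 1.2

*Part 1.* Let $w$ be the word representing $U_\ell$ in the temporal gauge, and set $W(\ell)=\omega(w;m^*,\varepsilon)$. Constants may now depend on $\ell$. Let $z$ run over the vectors with $\ell+z\subset\Lambda$. For small $\lambda>0$ and arbitrary $c_z\in\{\pm1,\pm i\}$, put

$$
S'=\frac\lambda2\sum_z\big(c_zw_z+\bar c_zw_z^{-1}\big).
$$

Then $\|J(S')\|\le C\lambda$, and (5.1) applies to $S_\Lambda+S'$. The fixed point is bounded and holomorphic in $J$, so it is Lipschitz on $\|J\|\le\eta/2$. By (3.8) and (3.12),

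$$
\Phi(\boldsymbol\mu,S_\Lambda+S')-\Phi(\boldsymbol\mu,S_\Lambda)-\lambda\sum_z\operatorname{Re}\big(c_zW(\ell)\big)
\le C\lambda\Big(\lambda L^d+\sum_x\|\mu_x-\mu^*\|+L^{d-1}\Big).
$$

The right side is at most $\frac12\Delta+C(\lambda^2L^d+L^{d-1})$. Now (5.1), (5.3) and (5.4) give, for the normalized measure in (1.1),

$$
\limsup_{n\to\infty}\frac1{n^2}\log\mathbb E\exp\Big(n^2\lambda\sum_z\operatorname{Re}\big[c_z(\operatorname{tr}U_{\ell+z}-W(\ell))\big]\Big)\le C\big(\lambda^2L^d+L^{d-1}\big).
$$

The marginal of $\mathbb P_n$ on $\Lambda$ has density at most $e^{Cn^2L^{d-1}}$ with respect to this measure. So the same bound holds under $\mathbb P_n$.

Sum over all choices of $(c_z)$, whose number does not depend on $n$, and use $|u|\le2\max_c\operatorname{Re}(cu)$. Jensen's inequality and translation invariance then yield

$$
\limsup_{n\to\infty}\mathbb E_n\big|\operatorname{tr}U_\ell-W(\ell)\big|\le C\Big(\lambda+\frac1{\lambda L}\Big).
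$$

Let $L\to\infty$ and then $\lambda\to0$.

*Part 2.* Apply part 1 to a temporal plaquette traversed $k$ times. The limit is $\omega(P_x^k;m^*,\varepsilon)=\hat\mu^*(k)$, so the limiting spectral measure is $\mu^*$. Its stated properties follow from (4.7), the signs of $H$ and $H'$, and the fact that $\cos^2(\theta_c/2)=1-a_+$ has a simple zero at $\tau_c$.

*Part 3.* It suffices to bound $\omega(\cdot\,;m^*,S)$ for $S$ equal to $\varepsilon$ times a finite sum of plaquettes, uniformly in that sum.

Read $U_x$ as a step along the projection of $x$ to $\mathbb Z^{d-1}$, and $P_x^{\pm1}$ as a pause at its initial vertex. Call a word a *path of level $y$* if it spells a path and consists of letters of time $y$ and letters $U^{\pm1}$ of time $y-1$. We claim:

- (a) $K_x$ is a series of closed paths, based at the terminal vertex of $x$, in the letters $U^{\pm1}$ of time $t(x)$.
- (b) If $w$ is a path of level $y$ containing a letter of time $y$, then every word in $\mathcal Rw$ is a path of level $y$ with the same endpoints. It has at most three more letters of time $y-1$ than $w$.

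All cuts in (3.1) occur at the initial vertex of $x$, so (a) at time $y$ implies (b) at level $y$. By (3.4), statement (b) at all levels above $y$ implies (a) at time $y$. Both claims follow by downward induction.

The rectangle is represented by $wu$, where $w$ is a straight path of $k$ steps at time $l$ and $u$ is its reverse at time $0$. The endpoints of $w$ are distinct, so rewriting $w$ never produces a constant. Iterating (3.5) gives

$$
\omega(wu)=\sum_{j\ge0}\omega\Big(\big[\Pi_0(\mathcal R\Pi_0^\perp)^jw\big]\,u\Big).
$$

Any path with these endpoints has at least $k$ steps. By (b), descending one level takes at least $k/3$ applications of $\mathcal R$, so the terms with $j<kl/3$ vanish. Lemma 3.2 and $|\omega|\le1$ now give

$$
|\omega(wu)|\le\frac{\xi^{2k}\,\gamma^{-2kl/3}}{1-\gamma^{-2}} .\qquad∎
$$

## Appendix A. The critical curve to second order

Let $m$ be the moment sequence of an even measure in $\mathcal M$, and let $\omega=\omega(\cdot\,;m,\varepsilon)$. At $\varepsilon=0$ we have $K=0$, and $\omega$ is the limit of $\mathbb E_{\mathbf C}\operatorname{tr}$. In this case, on a word in the $U$'s whose letters lie over distinct spatial edges, $\mathcal R$ lowers one letter by one time step and multiplies by $m_1$. Hence (3.4) gives

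$$
K_x=\frac{J_x}{1-m_1^4}+O(\varepsilon^2).
$$

Write $U_q=g_1g_2g_3g_4$. Let $g_i'$ be $g_i$ lowered by one time step, and put $w^{(i)}=g_1'\cdots g_i'\,g_{i+1}\cdots g_4$. We apply (3.5) to $w^{(i-1)}$ with $u=1$. With $g_i=U_x^{\pm1}$, set

$$
A=g_1\cdots g_{i-1},\quad A'=g_1'\cdots g_{i-1}',\quad B=g_{i+1}\cdots g_4,\quad Q=U_{x-1}^{-1}P_xU_{x-1},\quad\beta=\frac{\varepsilon}{2(1-m_1^4)} .
$$

To first order, the last term of (3.1) may be evaluated with the trace at $\varepsilon=0$. That trace is invariant when all the $U$'s over one spatial edge are multiplied by a phase. So only the word of $J_x$ that comes from $U_q^{-1}$ contributes, and its contribution is

$$
\beta\,\omega(A'A^{-1})-\beta\cdot
\begin{cases}\omega(A'P_x^{-1}A^{-1}B^{-1}QB),&g_i=U_x,\\ \omega(A'QA^{-1}B^{-1}P_x^{-1}B),&g_i=U_x^{-1}.\end{cases}
$$

Averaging over $U_{x-1}$ replaces $Q$ by $m_1$. Averaging over $P_x$ then replaces $P_x^{-1}$ by $m_1$. Similarly, $\omega(A'A^{-1})=m_1^{i-1}$. Therefore

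$$
\omega(w^{(i-1)})=m_1\,\omega(w^{(i)})+\beta(1-m_1^2)\,m_1^{i-1}+O(\varepsilon^2),\qquad i=1,\dots,4 .
$$

By translation invariance, $\omega(w^{(4)})=\omega(w^{(0)})$. Solving the four equations gives $\omega(U_q)=\beta(1+m_1^4)+O(\varepsilon^2)$. By (3.9) and analytic continuation in $m$,

$$
F=\frac{(d-2)\varepsilon^2}{8}\cdot\frac{1+m_1^4}{1-m_1^4}+O(\varepsilon^3),
$$

and hence

$$
V(s)=\Big(\tau+\frac{(d-2)\,\varepsilon^2m_1^3}{(1-m_1^4)^2}\Big)(1-2s)+O(\varepsilon^3).
$$

On the critical curve, $a=1$, $m_1=\frac12+O(\varepsilon)$ and $H(1)=0$. By (4.1), the last condition reads

$$
1-\tau_c-\frac{32(d-2)}{225}\,\varepsilon^2=O(\varepsilon^3).
$$

Since $\tau_c$ is even, (1.4) follows.

## References

1. M. Billó, M. Caselle, A. D'Adda and S. Panzeri, Finite temperature lattice QCD in the large $N$ limit, arXiv:hep-th/9610144.
2. F. Bursa and M. Teper, Strong to weak coupling transitions of $SU(N)$ gauge theories in $2+1$ dimensions, arXiv:hep-th/0511081.
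3. S. Cao, R. Nissim and S. Sheffield, Dynamical approach to area law for lattice Yang–Mills, preprint, 2025.
4. S. Chatterjee, Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit, *Comm. Math. Phys.* 366 (2019), 203–268.
5. Y. Chen, S.-X. Xu and Y.-Q. Zhao, Asymptotics of the partition function of the perturbed Gross–Witten–Wadia unitary matrix model, arXiv:2505.16739.
6. B. Collins, A. Guionnet and E. Maurel-Segala, Asymptotics of unitary and orthogonal matrix integrals, *Adv. Math.* 222 (2009), 172–215.
7. C. J. Earle and R. S. Hamilton, A fixed point theorem for holomorphic mappings, *Proc. Sympos. Pure Math.* 16 (1970), 61–65.
8. A. Figalli and A. Guionnet, Universality in several-matrix models via approximate transport maps, *Acta Math.* 217 (2016), 81–176.
9. F. Green and S. Samuel, The large-$N$ phase transition in the $U(N)$ lattice gauge theory, *Phys. Lett. B* 103 (1981).
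10. D. J. Gross and E. Witten, Possible third-order phase transition in the large-$N$ lattice gauge theory, *Phys. Rev. D* 21 (1980), 446–453.
11. F. Hiai and D. Petz, A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices, *Ann. Inst. H. Poincaré Probab. Statist.* 36 (2000), 71–85.
12. J. Jafarov, Wilson loop expectations in $SU(N)$ lattice gauge theory, arXiv:1610.03821.
13. F. Karsch, $SU(N)$ gauge theory couplings on asymmetric lattices, *Nucl. Phys. B* 205 (1982), 285–300.
14. T. Lemoine, The heat-kernel master field on $\mathbb Z^d$ at strong coupling, arXiv:2606.28945.
15. R. Narayanan and H. Neuberger, A survey of large $N$ continuum phase transitions, arXiv:0710.0098.
16. R. Nissim, $U(N)$ lattice Yang–Mills in the 't Hooft regime, preprint, 2025.
17. H. Shen, Anisotropic lattice Yang–Mills: mass gap at semi-strong couplings, arXiv:2611.39042.
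18. H. Shen, R. Zhu and X. Zhu, A stochastic analysis approach to lattice Yang–Mills at strong coupling, *Comm. Math. Phys.* 400 (2023), 805–851.
19. D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory VI, *Adv. Math.* 146 (1999), 101–166.
20. S. R. Wadia, $N=\infty$ phase transition in a class of exactly soluble model lattice gauge theories, *Phys. Lett. B* 93 (1980), 403–410.
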